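\documentclass[a4paper,11pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\hL}{\mathfrak{h}}
\newcommand{\lL}{\mathfrak{l}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\uL}{\mathfrak{u}}
\newcommand{\zL}{\mathfrak{z}}
\newcommand{\Rad}{\mathsf{R}}
\DeclareMathOperator{\Hom}{Hom}
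\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{req}{Remark}

\title{\textbf{Solvability of invariant systems of differential equations\\ on all symmetric spaces of non-compact type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Olbrich and Palmirotta for every Riemannian symmetric space $G/K$ of non-compact type: an invariant system $Df=g$ between homogeneous vector bundles has a smooth solution whenever $g$ satisfies the algebraic integrability condition. We also prove local solvability. In particular, the Kashiwara--Schmid vanishing theorem extends from Harish-Chandra modules to all $(\g,K)$-modules.
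\end{abstract}

\tableofcontents

\section{Introduction}

On $\R^n$, a system $Df=g$ with constant coefficients has a smooth solution as soon as $g$ satisfies the differential relations that hold between the rows of $D$. This is a theorem of Ehrenpreis, Malgrange and Palamodov, see \cite[Sect.~7.6]{Ho}. On a symmetric space $X=G/K$ of non-compact type, Helgason \cite{He} showed that every non-zero scalar invariant differential operator is surjective.

Olbrich and Palmirotta \cite{OP} conjectured that the Euclidean theorem on systems carries over to invariant operators between homogeneous vector bundles over $X$, and proved this for the hyperbolic plane $\HH^2$. They dualize, take Fourier transforms, solve the resulting division problem for each $K$-type $\mu$, and sum over $\mu$. The summation requires estimates that are polynomial in $\mu$, and such estimates were missing already for $\HH^2\times\HH^2$.

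Here we prove the conjecture, and its local version, for all $X$. The result is stated in Section~\ref{s:conj} (Thm.~\ref{t:main} and Cor.~\ref{c:main}), where we also list the cases known before.

In Section~\ref{s:strat} we set up an induction on the real rank. We keep the framework of \cite{OP}, but ask for less. We solve the dual equation $dv=u$ only after multiplying $u$ by an element $z$ of an ideal of finite codimension in the center $Z(\g)$ of $\U(\g)$, and we allow supports to grow. The finitely many infinitesimal characters that this misses are covered by a theorem of Kashiwara and Schmid. The inductive step runs through the Levi factors $L$ of the maximal parabolic subgroups $Q$:
\[
\begin{tikzcd}[column sep=huge]
du=0 \text{ on } G/K \arrow[r,"\text{Radon transform}"] \arrow[d,dashed] & d_L\Rad u=0 \text{ on } L/K_L \arrow[d,"\text{induction}"]\\
dv=zu \text{ on } G/K & d_Lv_Q=\kappa_Q\Rad u \text{ on } L/K_L. \arrow[l,"\sum_Q T_Q\theta_Q"']
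\end{tikzcd}
\]
The lower arrow is an average $T_Q$ over the Weyl group, preceded by a multiplier $\theta_Q$ that cancels its poles. In Section~\ref{s:levi} we show that on the $K$-type $\mu$ it suffices for $\theta_Q$ to be divisible by $O(|\mu|)$ translates of one polynomial, all in the same direction. In Section~\ref{s:est} we construct partitions of unity from such multipliers, with bounds independent of $\mu$. The proof is completed in Section~\ref{s:end}.

Several ingredients have earlier sources. Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS} combined Weyl group averages with exponential decay in the $K$-type to treat a single spherical principal series. Multipliers on a Cartan subalgebra are due to Arthur \cite{Ar}. Describing Paley--Wiener spaces by jets follows van den Ban and Souaifi \cite{BS}. The shift argument of Section~\ref{s:bfun} is modelled on Bernstein's $b$-functions and on the use of finite-dimensional representations in \cite{VW}.

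\section{The conjecture}\label{s:conj}

\subsection{Invariant differential operators and resolutions}

Throughout, $G$ is a connected semisimple Lie group with finite center and without compact factors, $K$ is a maximal compact subgroup, and $\g=\kk\oplus\pL$ is the Cartan decomposition. The trivial group is allowed. For the induction we need a flat factor. So let $\zL$ be a Euclidean vector space, and put $X_+=X\times\zL$ and $\g_+=\g\oplus\zL$. For $0<r\le\infty$, let $B_r\subset X_+$ be the product of the open balls of radius $r$ around the base points.

Let $E$ be a finite-dimensional unitary representation of $K$, let $\tilde E$ be its dual, and let $\tilde\E\to X_+$ be the homogeneous bundle with fiber $\tilde E$. We put
\[
\cC_r(E)=C^\infty(B_r,\tilde\E),\qquad \cE_r(E)=\cC_r(E)',\qquad P(E)=\U(\g_+)\otimes_{\U(\kk)}E,
\]
and omit the index $r=\infty$. Thus $\cE_r(E)$ is a space of compactly supported distributions, with the strong topology. Its bounded sets are the equicontinuous ones. The distributions supported at the base point $o$ form the subspace $P(E)$. Every $(\g_+,K)$-map $d:P(E)\to P(E')$ extends uniquely to an invariant differential operator $d:\cE(E)\to\cE(E')$, and all invariant differential operators arise in this way \cite[Sect.~2.1]{OP}. We denote the transpose by $d^t:\cC(E')\to\cC(E)$.

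By a \emph{module} we mean a finitely generated $(\g_+,K)$-module. The $P(E)$ are projective and Noetherian, so every module $V$ has a resolution
\begin{equation}\label{e:res}
\cdots\xrightarrow{d}P(E_2)\xrightarrow{d}P(E_1)\xrightarrow{d}P(E_0)\to V\to0 .
\end{equation}
Let $H^q_r(V)$ be the cohomology of $(\cC_r(E_\bullet),d^t)$, and let $H^q_0(V)=\varinjlim_{r\to0}H^q_r(V)$ be the cohomology of germs at $o$. These spaces do not depend on the resolution, are contravariant in $V$, and fit into long exact sequences. They vanish for $q>\dim X_+$, because the relative Koszul resolution bounds the projective dimension of $V$ by $\dim X_+$.

\subsection{Statement of the result}

Let $D:C^\infty(X,\E_\gamma)\to C^\infty(X,\E_\tau)$ be an invariant differential operator. Choose an exact sequence
\begin{equation}\label{e:tilde}
P(\tilde E_\delta)\xrightarrow{\widetilde D^t}P(\tilde E_\tau)\xrightarrow{D^t}P(\tilde E_\gamma).
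\end{equation}
Then $\widetilde Dg=0$ is the integrability condition for $Df=g$.

\begin{conj}[\cite{OP}, Conj.~1]\label{conj}
The sequence
\begin{equation}\label{e:conj}
C^\infty(X,\E_\gamma)\xrightarrow{D}C^\infty(X,\E_\tau)\xrightarrow{\widetilde D}C^\infty(X,\E_\delta)
\end{equation}
is exact.
\end{conj}

\begin{thm}\label{t:main}
For all $G$ and $\zL$, every module $V$ and every $q\ge1$, we have $H^q_\infty(V)=0$ and $H^q_0(V)=0$.
\end{thm}

\begin{cor}\label{c:main}
Conj.~\ref{conj} holds for every $X$ and every $D$. The sequence \eqref{e:conj} is also exact on $K$-finite sections and on germs of smooth sections. The $K$-finite vectors $C^\infty(G)_K$ of the right regular representation form an injective object in the category of all $(\g,K)$-modules.
\end{cor}

\begin{proof}
Take $\zL=0$. The sequence \eqref{e:tilde} begins a resolution of the cokernel of $D^t$. So the case $q=1$ gives exactness on $X$ and on germs at $o$, hence on germs at every point. Projection to $K$-types gives the $K$-finite statement. Finally, $\Hom_{(\g,K)}(P(E),C^\infty(G)_K)=\cC(E)$. The case $q=1$ therefore says that every map to $C^\infty(G)_K$ from a submodule of $P(E)$ extends to $P(E)$. This is Baer's criterion.
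\end{proof}

To our knowledge, the following cases of the conjecture were available before, compare \cite[Sect.~2.2]{OP}.
\begin{itemize}
\item For arbitrary $X$, it was known for the de Rham complex, for scalar operators \cite{He}, and for determined elliptic operators \cite{Ma}.
\item Kashiwara and Schmid \cite{KS,Ka} settled the operators that occur in a resolution of a Harish-Chandra module.
\item Oshima, Saburi and Wakayama \cite{OSW} announced the case of trivial $K$-representations.
\item Olbrich and Palmirotta \cite{OP} proved it for $\HH^2$, there also on balls. They proved the $K$-finite version for products of hyperbolic planes, and announced the conjecture for real hyperbolic spaces.
\end{itemize}
Our proof uses the following three solvability theorems.
\begin{itemize}
\item[(EMP)] If $G$ is trivial, then $H^q_r(V)=0$ for all $q\ge1$ and $0<r\le\infty$ \cite[Thms.~7.6.13, 7.6.14]{Ho}.
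\item[(KS)] If $\zL=0$ and $V$ is irreducible, then $H^q_\infty(V)=0$ for $q\ge1$ \cite{KS,Ka}. As in \cite{OP}, we quote this for groups with finite center. If $G$ is linear, our induction invokes it only for linear groups.
\item[(CK)] Let $D$ be a linear differential operator with analytic coefficients, all of whose prolongations have constant rank. If $g$ is analytic and $Df=g$ has a formal power series solution at every point, then it has an analytic solution near every point. This is the linear Cartan--K\"ahler theorem \cite{Go,Sp}. It is needed only for $H^q_0$.
\end{itemize}

\section{General strategy}\label{s:strat}

\subsection{Duality and reduction to the inductive step}

Let $(P(E_q),d)_{q\ge0}$ be a complex. For $q\ge1$, let $\cZ_{q,r}$ be the kernel of $d$ in $\cE_r(E_q)$. Let $\cZ_{0,r}$ be the closure of $d\cE_r(E_1)$ in $\cE_r(E_0)$.

\begin{defn}\label{d:lift}
Let $z\in Z(\g)$ and $r\le r'$. We say that $z$ lifts from $r$ to $r'$ in degree $q$ if for every bounded $\cS\subset\cZ_{q,r}$ there is a bounded $\cS'\subset\cE_{r'}(E_{q+1})$ with $z\cS\subset d\cS'$. We say that $z$ \emph{lifts in degree $q$} if it lifts from $\infty$ to $\infty$ and, for every $r'>0$, from some $r>0$ to $r'$.
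\end{defn}

The last condition does not change if the $B_r$ are replaced by another neighborhood basis of $o$.

\begin{lem}\label{l:dual}
Consider a resolution \eqref{e:res}.
\begin{itemize}
\item[(a)] If $H^q_0(V)=0$, then for every $r'>0$ the restriction $H^q_{r'}(V)\to H^q_r(V)$ is zero for some $r>0$.
\item[(b)] If Thm.~\ref{t:main} holds for $V$, then $1$ lifts in every degree.
\item[(c)] If $q\ge 1$ and $z$ lifts in degrees $q-1$ and $q$, then $z^2$ annihilates $H^q_\infty(V)$ and $H^q_0(V)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\mathcal G^q_{r',r}$ be the Fr\'echet space of pairs $(g,f)\in\cC_{r'}(E_q)\times\cC_r(E_{q-1})$ with $d^tg=0$ and $d^tf=g|_{B_r}$. The Fr\'echet space of closed $g\in\cC_{r'}(E_q)$ is the union of the images of the $\mathcal G^q_{r',1/j}$. By Baire's theorem and the open mapping theorem, one of these images is the whole space.

(b) Given $r'$, choose $r\le r''\le r'$ such that $H^{q+1}_{r'}\to H^{q+1}_{r''}$ vanishes and, if $q\ge1$, so does $H^q_{r''}\to H^q_r$. If $r'=\infty$, take $r=r''=\infty$. Every $u\in\cZ_{q,r}$ annihilates the closed elements of $\cC_{r''}(E_q)$. Hence the functional $(g,f)\mapsto\langle u,f\rangle$ on $\mathcal G^{q+1}_{r',r''}$ depends only on $g$. For $u$ in a bounded set, these functionals of $g$ are equicontinuous by the open mapping theorem. The Hahn--Banach theorem extends them to an equicontinuous set of $v\in\cE_{r'}(E_{q+1})$, and $dv=u$.

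(c) Suppose that $z$ lifts from $r$ to $r''$ in degree $q-1$ and from $r''$ to $r'$ in degree $q$. Let $g\in\cC_{r'}(E_q)$ be closed. For $u\in\cZ_{q-1,r}$, choose $v\in\cE_{r''}(E_q)$ with $dv=zu$ and put $f(u)=\langle zv,g\rangle$. This does not depend on $v$, since $z\cZ_{q,r''}\subset d\cE_{r'}(E_{q+1})$. So $f$ is linear, and it is bounded on bounded sets. A closed subspace of the dual of a Fr\'echet--Schwartz space is bornological \cite[Chaps.~25, 26]{MV}, so $f$ is continuous. By Hahn--Banach and reflexivity, it is given by an element $f\in\cC_r(E_{q-1})$. For $u=du'$ with $u'\in\cE_r(E_q)$ we may take $v=zu'$. This gives $d^tf=(z^2)^tg$ on $B_r$.
\end{proof}

Most of the paper is devoted to the following statement.

\begin{thm}[Inductive step]\label{t:step}
Let $G$ be non-trivial. Assume Thm.~\ref{t:main} for all groups of smaller real rank and all flat factors. Then for every resolution \eqref{e:res} and every $q\ge0$ there is an ideal $J\subset Z(\g)$ of finite codimension, all of whose elements lift in degree $q$.
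\end{thm}

To deduce Thm.~\ref{t:main} we need one more lemma.

\begin{lem}\label{l:fin}
Thm.~\ref{t:main} holds if $V$ is annihilated by a maximal ideal of $Z(\g)$.
\end{lem}

\begin{proof}
First let $\zL=0$ and let $V$ be irreducible. By (KS), only $H^q_0$ remains, and we use the standard reduction to analytic germs, compare \cite{Sp}. Let $\Box$ be the Casimir element minus its eigenvalue on $V$. On the resolution we have $\Box=dh+hd$ for some homomorphisms $h$. The operator $\Box^t$ is elliptic with analytic coefficients. Given a closed germ $g$, solve $\Box^tf=g$. Then $\Box^td^tf=0$, so $d^tf$ is analytic. Thus $g$ is cohomologous to the closed analytic germ $h^td^tf$. The complex of formal power series at $o$ is the algebraic dual of $P(E_\bullet)$, so it is exact in positive degrees. By homogeneity, this holds at every point, and all prolongations of $d^t$ have constant rank. Now (CK) applies.

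In general, a non-zero $V$ contains an irreducible $(\g,K)$-submodule $V_1$, because finitely generated $(\g,K)$-modules with an infinitesimal character have finite length. By Schur's lemma, $\U(\zL)V_1\cong V_1\otimes V_2$ for a cyclic $\U(\zL)$-module $V_2$. As $V$ is Noetherian, it has a finite filtration with quotients of this form. So we may assume $V=V_1\otimes V_2$, and we use the tensor product of resolutions of $V_1$ and $V_2$.

Completed tensor products preserve exact sequences of nuclear Fr\'echet spaces. By (EMP), every class in $H^q_{r'}(V)$ is therefore represented in $\mathcal K\hat\otimes H^0_{r'}(V_2)$, where $\mathcal K$ is the space of closed sections of degree $q$ for $V_1$ on the ball of radius $r'$. By the first part and Lem.~\ref{l:dual}(a), the map $\mathcal G^q_{r',r}\to\mathcal K$ is onto for some $r>0$, and we can take $r=\infty$ if $r'=\infty$. It remains onto after tensoring with $H^0_{r'}(V_2)$. So the class vanishes on $B_r$.
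\end{proof}

\begin{proof}[Proof of Thm.~\ref{t:main}, assuming Thm.~\ref{t:step}]
We use induction on the real rank, starting from (EMP). For fixed $G$ and $\zL$ we use descending induction on $q$. Write $H^q$ for $H^q_\infty$ or $H^q_0$, and suppose that $q\ge1$ and that $H^{q+1}$ vanishes on all modules.

Let $\mathfrak P\subset Z(\g)$ be maximal among the annihilators of non-zero vectors of $V$. It is prime, and the vectors killed by $\mathfrak P$ form a non-zero submodule that is torsion free over $Z(\g)/\mathfrak P$. So $V$ has a finite filtration with quotients of this kind, and we may assume that $V$ itself is torsion free over $Z(\g)/\mathfrak P$.

If $\mathfrak P$ is a maximal ideal, apply Lem.~\ref{l:fin}. Otherwise $\mathfrak P$ contains no ideal of finite codimension. By Thm.~\ref{t:step}, some $z\notin\mathfrak P$ lifts in degrees $q-1$ and $q$. Since $z^2$ is injective on $V$, the sequence
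\[
H^q(V)\xrightarrow{z^2}H^q(V)\to H^{q+1}(V/z^2V)=0
\]
is exact. Its first map is zero by Lem.~\ref{l:dual}(c). Hence $H^q(V)=0$.
\end{proof}

\subsection{The Paley--Wiener--Schwartz theorem for families of $K$-types}\label{s:pw}

Fix an Iwasawa decomposition $G=NAK$. Let $M=Z_K(A)$, and let $W_\aL$ be the Weyl group of $\aL$. For $\nu=(\lambda,\zeta)\in\aL_\C^*\times\zL_\C^*$ and $\tilde e\in\tilde E$, define $e_{\nu,\tilde e}\in\cC(E)$ by
\[
e_{\nu,\tilde e}(nak,y)=a^{\lambda+\rho}e^{\zeta(y)}k^{-1}\tilde e .
\]
The Fourier transform $\cF u(\nu,k)\in E$ of $u\in\cE(E)$ is given by $\langle\cF u(\nu,k),\tilde e\rangle=\langle k^{-1}u,e_{\nu,\tilde e}\rangle$.

For $\zL=0$, let $PWS_{R,N}$ be the Fr\'echet space of smooth $M$-equivariant maps $\psi:\aL^*_\C\times K\to E$ that are holomorphic in $\lambda$, satisfy Delorme's intertwining conditions, and have finite seminorms
\[
\sup\,(1+|\lambda|^2)^{-N-j/2}e^{-R|\re\lambda|}\,|l_Y\psi(\lambda,k)|,\qquad Y\in\U(\kk)\text{ of order }j .
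\]
We need only two facts about the intertwining conditions: they hold for all Fourier transforms, and each involves only a finite jet in $\lambda$ at finitely many points. The following theorem was deduced in \cite{OP2} from \cite{De}, see also \cite[Sect.~3.1]{OP}.
\begin{itemize}
\item[(PWS)] $\cF$ is injective. Every $\psi\in PWS_{R,N}$ is the transform of a distribution supported in $\overline B_R$, and $\cF^{-1}:PWS_{R,N}\to\cE(E)$ is continuous.
\end{itemize}

For $(\mu,E_\mu)\in\widehat K$, let $d_\mu$ be the dimension and $|\mu|$ the length of the highest weight. For a $K$-module $V$, put ${}_\mu V=\Hom_K(E_\mu,V)$. For $u\in{}_\mu\cE(E)$, define $\hat u(\nu)\in\Hom_M(E_\mu,E)$ by $\hat u(\nu)x=\cF(u(x))(\nu,1)$. If $d:P(E)\to P(E')$, then $\widehat{du}=\hat d\,\hat u$ for a polynomial $\hat d(\nu)\in\Hom_M(E,E')$.

\begin{defn}
An entire function $\varphi(\nu)\in\Hom_M(E_\mu,E)$ is \emph{admissible} if, for each $\zeta$, the function $\varphi(\cdot,\zeta)$ agrees to any given order on any given finite set with $\hat h(\cdot,\zeta)$ for some $h\in{}_\mu P(E)$.

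Consider families indexed by $\iota$, with $K$-types $\mu=\mu(\iota)$. A family $u_\iota\in{}_\mu\cE_r(E)$ is \emph{moderate in $\cE_r$} if the set of all $(1+|\mu|)^{-N}u_\iota(x)$ with $|x|\le1$ is bounded for some $N$. A family of functions $\varphi_\iota$ has \emph{type $R$} if
\[
|\varphi_\iota(\nu)|\le C(1+|\mu|+|\nu|)^Ne^{R(|\re\lambda|+|\re\zeta|)}
\]
with $C$ and $N$ independent of $\iota$.
\end{defn}

\begin{prop}\label{p:pw}
Let $0<R<\infty$.
\begin{itemize}
\item[(a)] If $(u_\iota)$ is moderate in $\cE_R$, then the $\hat u_\iota$ are admissible and form a family of type $R$.
\item[(b)] A family of admissible functions of type $R$ is the transform of a unique family $(u_\iota)$, and this family is moderate in $\cE_{2R}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The bound follows from $|\log a|\le\dist(nak\cdot o,o)$. A linear form on the jets of $\hat u(\cdot,\zeta)$ at a finite set can be written as $u\mapsto\sum_i\langle u(e_i),f_i\rangle$, where $(e_i)$ is a basis of $E_\mu$ and the $f_i$ are analytic sections. By averaging, we may assume that $\sum e_i\otimes f_i$ is $K$-invariant. If the form vanishes on ${}_\mu P(E)$, it then vanishes on $\Hom(E_\mu,P(E))$. So the $f_i$ vanish to infinite order at $o$, and are zero. This proves admissibility.

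(b) Let first $\zL=0$. By admissibility, $\psi(\lambda,k)=\varphi_\iota(\lambda)k^{-1}x$ satisfies the intertwining conditions. It lies in a fixed $PWS_{R,N}$, and for $|x|\le1$ each of its seminorms is bounded by a polynomial in $|\mu|$. The bilinear form $\langle\cF^{-1}\psi,f\rangle$ on $PWS_{R,N}\times\cC_{2R}(E)$ is separately continuous, hence continuous. This gives the assertion.

In general, the same argument applied for each $\zeta$ gives distributions $u_{\iota,\zeta}$ on $X$. They are entire in $\zeta$ and satisfy
\[
|\langle u_{\iota,\zeta}(x),f\rangle|\le(1+|\mu|+|\zeta|)^{N'}e^{R|\re\zeta|}\,|x|\,p(f)
\]
for one continuous seminorm $p$. Now apply the Euclidean Paley--Wiener--Schwartz theorem in $\zeta$.
\end{proof}

Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$. Put $\hL=(\mathfrak t\oplus\aL)_\C$ and $\ell=\dim\hL$. Real parts in $\hL^*$ refer to the real form $i\mathfrak t^*\oplus\aL^*$. Let $W\supset W_M$ be the Weyl groups of $\g_\C$ and $\mathfrak m_\C$, and identify $Z(\g)=\C[\hL^*]^W$. For $\sigma\in\widehat M$, let $\Lambda_\sigma\in i\mathfrak t^*$ represent the infinitesimal character. A $W_M$-invariant entire function $\theta$ on $\hL^*$ acts on functions with values in $\Hom_M(E_\mu,E)$ by
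\[
(\theta\varphi)(\nu)_\sigma=\theta(\Lambda_\sigma+\lambda)\,\varphi(\nu)_\sigma ,
\]
where the index $\sigma$ denotes the $\sigma$-isotypic block. Then $\widehat{zu}=z\hat u$ for $z\in Z(\g)$. A $W$-invariant $\theta$ preserves admissibility, because it agrees with an invariant polynomial to any order on any finite set.

We will use two standard facts on entire functions.

\begin{lem}\label{l:ent}
Let $F$ be entire on $\C^j$ with $|F(x)|\le C(1+|x|)^Ne^{R|\re x|}$.
\begin{itemize}
\item[(a)] If $p\ne0$ is a polynomial and $F/p$ is entire, then $F/p$ satisfies the same bound, up to a factor depending only on $p,N,R$.
\item[(b)] If $|F(iy)|\le C_0(1+|y|)^{N_0}$ for real $y$, then $|F(x)|\le2^{N_0}C_0(1+|x|)^{N_0}e^{R|\re x|}$ for all $x$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is the Ehrenpreis--Malgrange division lemma, see \cite[Sects.~4 and 5.1]{OP}. For (b), let $x_0$ be a real unit vector and apply the Phragm\'en--Lindel\"of principle to $F(iy+tx_0)e^{-Rt}(1+|y|+t)^{-N_0}$ on $\re t\ge0$.
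\end{proof}

Fix an orthonormal basis $(e_i)$ of each $E_\mu$. For $u\in\cE(E)$, define $u_{\mu,i}\in{}_\mu\cE(E)$ by
\[
u_{\mu,i}(x)=d_\mu\int_K(k^{-1}x,e_i)\,ku\,dk .
\]
Then $u=\sum_{\mu,i}u_{\mu,i}(e_i)$. If $u$ runs through a bounded subset of $\cE_r(E)$, the $u_{\mu,i}$ form a moderate family. Their transforms are exponentially small where $|\lambda|$ is small compared with $|\mu|$, as in the geometric inclusion of \cite{GKKS}.

\begin{lem}\label{l:decay}
For $0<r<\infty$ there are $c_r,\epsilon_r>0$ such that, uniformly for $u$ in any bounded subset of $\cE_r(E)$,
\[
|\hat u_{\mu,i}(\nu)|\le C(1+|\mu|+|\nu|)^Ne^{c_r|\lambda|-\epsilon_r|\mu|+r|\re\zeta|}.
\]
One can take $c_r=1$ for small $r$, and $\epsilon_r\to\infty$ as $r\to0$.
\end{lem}

\begin{proof}
There are analytic maps $H:\pL\to\aL$ and $k_0:\pL\to K$ such that
\[
e_{\nu,\tilde e}(k^{-1}\exp Y,y)=e^{(\lambda+\rho)(H(Y'))+\zeta(y)}\,k\,k_0(Y')\tilde e,\qquad Y'=\Ad(k^{-1})Y .
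\]
They extend holomorphically to a neighborhood of $\pL$ in $\pL_\C$. Put $K_\epsilon=K\exp\{iY_0: Y_0\in\kk,\ |Y_0|\le\epsilon\}$. For given $r$ and small $\epsilon$, all $Y'$ with $k\in K_\epsilon$ and $|Y|\le r$ lie in this neighborhood. Let $c_r\geq 1$ bound $|H(Y')|$ there. The same holds for given $\epsilon$ and small $r$, and then $|H(Y')|\le1$ because $H(0)=0$. So $\cF u(\nu,\cdot)$ is holomorphic near $K_\epsilon$, and is bounded on $K_\epsilon$ by $C(1+|\nu|)^Ne^{c_r|\lambda|+r|\re\zeta|}$.

Now $\hat u_{\mu,i}(\nu)x=d_\mu\int_K(kx,e_i)\cF u(\nu,k)\,dk$. Let $\Phi$ be holomorphic near $K_\epsilon$ and bounded by $1$ on $K_\epsilon$, and put $\Phi_\mu=\int_K\Phi(k)\mu(k)\,dk$. Shifting the contour gives $\|\Phi_\mu\,\mu(\exp iY_0)\|\le1$ for $|Y_0|\le\epsilon$. The average of $\mu(\exp iY_0)$ over an adjoint orbit is the scalar $d_\mu^{-1}\operatorname{tr}\mu(\exp iY_0)$. For suitable $Y_0$ this is at least $d_\mu^{-1}e^{\epsilon|\mu|}$. Hence $\|\Phi_\mu\|\le d_\mu e^{-\epsilon|\mu|}$.
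\end{proof}

\section{Passing to a Levi subgroup and back}\label{s:levi}

\subsection{The Radon transform}

Let $Q=LU\supset MAN$ be a maximal proper parabolic subgroup. Put $K_L=K\cap L$ and $\pL_L=\pL\cap\lL$, and choose $H_0\in\aL$ with centralizer $L$. An index $L$ denotes the analogues on $(L/K_L)\times\zL$ of the spaces defined above, and ${}_\mu V=\Hom_{K_L}(E_\mu,V)$ for a $K_L$-module $V$. We have $L/K_L=X_1\times\R$, where $X_1$ is the symmetric space of the analytic subgroup $G_1$ belonging to the non-compact simple ideals of $\lL$. This group has finite center and smaller real rank than $G$.

Restriction to $L$ identifies the left $U$-invariant elements of $\cC(E)$ with $\cC_L(E)$. The transpose of the resulting inclusion is the Radon transform $\Rad:\cE(E)\to\cE_L(E)$. It is $Q$-equivariant, with $U$ acting trivially on the target. It maps $\cE_r$ continuously to $\cE_{L,r}$, since $ulK\mapsto lK_L$ does not increase distances. On $P(E)$ it is the quotient map
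\[
P(E)\to P(E)/\uL P(E)=P_L(E)=\U(\lL\oplus\zL)\otimes_{\U(\kk_L)}E .
\]
Every invariant operator $d$ induces an invariant operator $d_L$ with $\Rad d=d_L\Rad$.

For $v\in{}_\mu\cE_L(E)$, define $\hat v$ by pairing with the restrictions of the $e_{\nu,\tilde e}$. Then $\widehat{\Rad u}=\hat u$ and $\widehat{d_Lv}=\hat d\hat v$. We define \emph{$L$-admissible} functions by using ${}_\mu P_L(E)$ in place of ${}_\mu P(E)$. Prop.~\ref{p:pw}(a) holds for $L$, with the same proof. The map $h\mapsto\hat h$ is injective on ${}_\mu P_L(E)$. Indeed, the leading term of $\hat h$ is the restriction to $\aL\oplus\zL$ of the $K_L$-equivariant symbol of $h$, and $\pL_L=\Ad(K_L)\aL$.

Let $W_L\subset W$ be the Weyl group of $\lL_\C$. We identify $Z(\lL)$ with $\cB=\C[\hL^*]^{W_L}$ by the Harish-Chandra isomorphism, translated so that $\widehat{bv}=b\hat v$. Entire $W_L$-invariant functions preserve $L$-admissibility. Let $\Delta(\uL)$ be the set of roots of $\hL$ in $\uL_\C$, and put
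\[
\delta(\Lambda)=\prod_{\beta\in\Delta(\uL)}\langle\Lambda,\beta\rangle\in\cB,\qquad \chi=2\sum_{\beta\in\Delta(\uL)}\beta\in\aL^* .
\]
Then $\chi$ extends to the character $2\operatorname{tr}(\operatorname{ad}|_\uL)$ of $\lL$, and $\langle\chi,\beta\rangle>0$ for $\beta\in\Delta(\uL)$. We call $b\in\cB$ \emph{monic} if its top homogeneous component is a power of $\delta$, and we write
\[
b_n(\Lambda)=\prod_{j=0}^{n-1}b(\Lambda+j\chi).
\]

We also need homogeneous generators $\phi_1,\dots,\phi_\ell$ of $\C[\hL^*]^W$ and $\psi_1,\dots,\psi_\ell$ of $\cB$, where $\psi_1(\Lambda)=\Lambda(H_0)$. By Chevalley's theorem and the Killing form, we view them also as invariant polynomials on $\g$ and $\lL$. The Jacobian of a set of basic invariants is a multiple of the product of the positive roots. After rescaling $\phi_1$ we thus have
\begin{equation}\label{e:jac}
\det(\partial\phi_i/\partial\psi_j)=\delta .
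\end{equation}

\subsection{A $b$-function}\label{s:bfun}

\begin{prop}\label{p:b}
For every $E$ there are a monic $b\in\cB$ and a constant $C_0$ such that
\[
b_n\cdot{}_\mu P_L(E)\subset\cB\cdot\Rad({}_\mu P(E))\qquad\text{for all }\mu\in\widehat K\text{ and }n\ge C_0(1+|\mu|).
\]
\end{prop}

The proof uses a degree bound from invariant theory. We write $V[\mu]$ for an isotypic component.

\begin{lem}\label{l:deg}
Let $\cA$ be a finitely generated commutative algebra with a locally finite continuous $K$-action and an exhaustive $K$-stable algebra filtration. Then $(\cA\otimes E)[\mu]$ is generated over $\cA^K$ by finitely many elements of degree at most $C(1+|\mu|)$, with $C$ independent of $\mu$.
\end{lem}

\begin{proof}
The dominant weights of $K$ are the lattice points of a rational polyhedral cone. By Gordan's lemma, each $\mu$ is a sum of $O(|\mu|)$ members of a fixed finite set of dominant weights. Let $F$ be the sum of the corresponding irreducible representations. Then $\mu$ occurs in $S^jF$ for some $j=O(|\mu|)$. By Hilbert's theorem, $(\cA\otimes S(\tilde F))^K$ is a finitely generated algebra, and $(\cA\otimes S(\tilde F)\otimes E)^K$ is a finite module over it. Choose generators that are homogeneous in $S(\tilde F)$. Then $\Hom_K(S^jF,\cA\otimes E)$ is spanned over $\cA^K$ by products of one module generator and at most $j$ algebra generators.
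\end{proof}

\begin{proof}[Proof of Prop.~\ref{p:b}]
We may assume $\zL=0$. Write $P=P(E)$ and $P_L=P_L(E)$. Let $I$ be the $(\g,K)$-module parabolically induced from $P_L$, without $\rho$-shift. It consists of the $K$-finite maps $x:K\to P_L$ with $x(kl)=l^{-1}x(k)$ for $l\in K_L$. The algebra $\cB$ acts on $I$ pointwise and commutes with $(\g,K)$. By Frobenius reciprocity, $\gamma(p)(k)=\Rad(k^{-1}p)$ defines a homomorphism $\gamma:P\to I$. Put $\cJ=\cB\gamma(P)$. Since ${}_\mu I={}_\mu P_L$, we have to show that $b_nI[\mu]\subset\cJ$.

Let $\cP$ be the algebra of $K$-finite functions on $K/K_L$. It acts on $I$ by multiplication. Let $F$ be the $G$-module of complex quadratic forms on $\bigwedge^{\dim\uL}\g$, and let $\xi$ span $\bigwedge^{\dim\uL}\uL$. The functions $k\mapsto f(k\xi)$ with $f\in F$ form a subspace $\cP_1\subset\cP$. It contains $1$ and is stable under $K$ and under conjugation. It separates points, because $Q$ is the normalizer of $\uL$. By the Stone--Weierstrass theorem, the spans $\cP_n$ of $n$-fold products from $\cP_1$ exhaust $\cP$. In the same way, the coordinates of $\Ad(k)H_0$ generate $\cP$.

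Filter $P$, $P_L$, $I$ and $\cB$ by order. Let $\cA$ be the algebra of $K$-finite functions on $K\times_{K_L}\pL_L$ that are polynomial in the fibers. Then $\gr P=\C[\pL]\otimes E$ and $\gr I=\cA\otimes E$, and $\gr\gamma$ is the pull-back under $(k,Y)\mapsto\Ad(k)Y$. The algebra $\gr\cB=\C[\lL]^L$ acts through restriction to $\pL_L$. Since $\cA^K=\C[\pL_L]^{K_L}$ embeds in $\C[\aL]$, it is finite over $\gr\cB$. By Lem.~\ref{l:deg}, there are finitely many $x_i\in I[\mu]$, of orders $o_i=O(1+|\mu|)$, whose symbols generate $\gr I[\mu]$ over $\gr\cB$.

\emph{Step 1: $I[\mu]\subset\cP_n\cJ$ for $n\ge C_0(1+|\mu|)$.}
The natural $K_L$-map $s:P_L\to P$ preserves the order and satisfies $\Rad s=1$. The map $k\mapsto k\,s(x_i(k))$ is right $K_L$-invariant. Write it as $\sum_jf_j(k)p_j$, where $(p_j)$ is a basis of $P^{\le o_i}$ and $f_j\in\cP$. Then $x_i=\sum_jf_j\gamma(p_j)$. The $f_j$ are combinations of matrix coefficients of $P^{\le o_i}\otimes\tilde E_\mu$, whose weights have length $O(1+|\mu|)$. By Lem.~\ref{l:deg} applied to $\cP$, they lie in $\cP_n$ for some $n=O(1+|\mu|)$.

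\emph{Step 2: each $(I/\cJ)[\mu]$ is annihilated by a monic element.}
Let $\cA_0\subset\cA$ be the subalgebra generated by $\gr\cB$ and the pull-back of $\C[\pL]$. Then $\gr\cJ\supset\cA_0\otimes E$. For $Y\in\lL$, the gradient $\nabla\phi_i(Y)$ commutes with $H_0$. So it lies in $\lL$ and equals $\sum_j(\partial\phi_i/\partial\psi_j)(Y)\nabla\psi_j(Y)$. Since $\nabla\psi_1=H_0$, Cramer's rule and \eqref{e:jac} give $c_i\in\C[\lL]^L$ with
\[
\delta(Y)\Ad(k)H_0=\sum_ic_i(Y)\,\nabla\phi_i(\Ad(k)Y).
\]
The graded version of the first argument in Step 1 shows that $\cP$ and the pull-back of $\C[\pL]$ generate $\cA$. So every element of $\cA$ is multiplied into $\cA_0$ by a power of $\delta$. For large $N$ we therefore have
\[
\delta^Nx_i\equiv\sum_jb_{ij}x_j \pmod{\cJ},\qquad b_{ij}\in\cB,\quad\deg b_{ij}<N\deg\delta+o_i-o_j .
\]
The determinant of the matrix $\delta^N\mathrm{Id}-(b_{ij})$ is monic and annihilates $(I/\cJ)[\mu]$.

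\emph{Step 3: shifting.}
Let $t$ be the automorphism of $\U(\lL)$ with $t(Y)=Y+\chi(Y)$. It fixes $\kk_L$ and commutes with $K_L$. So it acts bijectively on $P_L$ and on each $I[\mu]$, commuting with $\cP$. On $\cB$ it is translation by $\chi$. For $Y\in\lL$ we have $(Yf)(\xi)=-\chi(Y)f(\xi)$. Hence $p\otimes f\mapsto f(\xi)\,t(\Rad p)$ is an $(\lL+\uL,K_L)$-map $P\otimes F\to P_L$. The corresponding $(\g,K)$-map $P\otimes F\to I$ has image $\cP_1\,t\gamma(P)$.

The module $P\otimes F\cong P(E\otimes F)$ is finitely generated. By Step 2, one monic $b$ therefore satisfies $b\,\cP_1\,t\cJ\subset\cJ$. Applying $t^j$ and multiplying by $\cP_j$ gives
\[
t^j(b)\,\cP_{j+1}\,t^{j+1}\cJ\subset\cP_j\,t^j\cJ .
\]
Thus $b_n\cP_nt^n\cJ\subset\cJ$. By Step 1, $I[\mu]=t^nI[\mu]\subset\cP_nt^n\cJ$ for $n\ge C_0(1+|\mu|)$.
\end{proof}

\subsection{Averaging over the Weyl group}

From now on we fix the resolution \eqref{e:res} and the degree $q$. We take $b$ and $C_0$ from Prop.~\ref{p:b} for $E_q\oplus E_{q+1}$. Let $\Sigma_0\subset\hL^*$ be the union of the spaces $\Lambda_\sigma+\aL^*_\C$, where $\sigma$ runs through the $M$-types of $E_q\oplus E_{q+1}$. This finite set of $M$-types is $W_\aL$-stable.

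Let $W'\subset W$ be the image of $N_K(\aL)\cap N_K(\mathfrak t)$. Then $W'/W_M=W_\aL$, and for given $\sigma$ each $s\in W_\aL$ has a lift that sends $\Lambda_\sigma+\lambda$ to $\Lambda_{s\sigma}+s\lambda$. For a function $\theta$ on $\hL^*$, put $\theta^\natural=\sum_{w\in W}\theta\circ w$.

\begin{lem}\label{l:a}
There is $a\in\cB$ that agrees on $\Sigma_0$ with a monic polynomial and vanishes on $w\Sigma_0$ for all $w\notin W_LW'$.
\end{lem}

\begin{proof}
Suppose that $\aL^*\cap w\aL^*$ contains $\lambda$ with $\delta(\lambda)\ne0$. For compatible orderings, dominant elements of $\aL^*$ are dominant for $\hL$. Hence $\lambda$ and $w^{-1}\lambda$ are $W_\aL$-conjugate, and $ww'$ fixes $\lambda$ for some $w'\in W'$. The stabilizer of $\lambda$ is generated by reflections, so it lies in $W_L$. Thus $w\in W_LW'$.

Consequently, for $w\notin W_LW'$ the space $\aL^*\cap w\aL^*$ is orthogonal to some $\beta\in\Delta(\uL)$. The $W_L$-stable set $\Sigma'=\bigcup_{w\notin W_LW'}w\Sigma_0$ therefore meets $\Sigma_0$ inside finitely many hyperplanes $\langle\Lambda,\beta\rangle=c_j$. The monic polynomial $a_0=\prod_j\prod_{\beta\in\Delta(\uL)}(\langle\Lambda,\beta\rangle-c_j)$ vanishes on $\Sigma'\cap W_L\Sigma_0$. By the Nullstellensatz, $a_0^N=a+a'$ with $a|_{\Sigma'}=0$ and $a'|_{W_L\Sigma_0}=0$. Average this identity over $W_L$.
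\end{proof}

Let $\lambda\in i\aL^*$ be regular. By Bruhat \cite{Br}, the unitary principal series $\pi_{\sigma,\lambda}$, $\sigma\in\widehat M$, are irreducible and pairwise inequivalent, and $\pi_{\sigma,\lambda}$ is unitarily equivalent to $\pi_{s\sigma,s\lambda}$ for $s\in W_\aL$. This has two consequences for any $E$, which we state for $\zL=0$.

First, $P(E)$ maps onto $\bigoplus_\sigma(\pi_{\sigma,\lambda})_K\otimes\Hom_K(E,\pi_{\sigma,\lambda})^*$. So the values $\hat h(\lambda)$, $h\in{}_\mu P(E)$, fill $\Hom_M(E_\mu,E)$. Second, Frobenius reciprocity is isometric for Hilbert--Schmidt norms, and turns composition with $\hat h(\lambda)_\sigma$ into the map $\Hom_K(E,\pi_{\sigma,\lambda})\to\Hom_K(E_\mu,\pi_{\sigma,\lambda})$ induced by $h$. So $\hat h(\lambda)_\sigma$ and $\hat h(s\lambda)_{s\sigma}$ have the same operator norm.

Hence there is a unique linear automorphism $c_s(\lambda)$ of $\Hom_M(E_\mu,E)$ with
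\begin{equation}\label{e:cs}
c_s(\lambda)\hat h(s\lambda)=\hat h(\lambda)\qquad\text{for all }h\in{}_\mu P(E).
\end{equation}
It maps the $s\sigma$-block isometrically onto the $\sigma$-block. Choosing elements $h$ whose values at one point form a basis, we see that $c_s$ extends to a rational function on $\aL_\C^*$. For arbitrary $\zL$ and entire $\varphi$, we define the meromorphic function
\[
T\varphi(\lambda,\zeta)=\frac{|W_LW'|}{|W_\aL|}\sum_{s\in W_\aL}c_s(\lambda)\,\varphi(s\lambda,\zeta).
\]

\begin{prop}\label{p:T}
The operator $T$ commutes with $\hat d$ for every invariant operator $d$. Let $E$ be $E_q$ or $E_{q+1}$, and let $\theta$ be entire and $W_L$-invariant.
\begin{itemize}
\item[(a)] If $a$ divides $\theta$ and $\varphi$ is admissible, then $T(\theta\varphi)=\theta^\natural\varphi$.
\item[(b)] Let $ab_n$ divide $\theta$, where $n\ge C_0(1+|\mu|)$. If $\varphi$ is $L$-admissible, then $T(\theta\varphi)$ is entire and admissible. If $\theta\in\cB$ and $x\in{}_\mu P_L(E)$, then $T(\theta\hat x)=\hat h$ for some $h\in{}_\mu P(E)$.
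\item[(c)] If a family of products $\theta_\iota\varphi_\iota$ as in (b) has type $R$, then so has the family $T(\theta_\iota\varphi_\iota)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\zeta$. The maps $\hat d(\lambda)c_s(\lambda)$ and $c_s(\lambda)\hat d(s\lambda)$ both send $\hat h(s\lambda)$ to $\widehat{dh}(\lambda)$. So they agree, and $T\hat d=\hat dT$.

(a) Admissible functions satisfy \eqref{e:cs}. So, with $\Lambda=\Lambda_\sigma+\lambda$, the $\sigma$-block of $T(\theta\varphi)$ is that of $\varphi$ multiplied by
\[
\frac{|W_LW'|}{|W'|}\sum_{w\in W'}\theta(w\Lambda)=\sum_{w\in W_LW'}\theta(w\Lambda)=\theta^\natural(\Lambda).
\]

(b) The last assertion follows from Prop.~\ref{p:b} and (a). For the first, let $\Pi(\lambda)$ be a common denominator of the $c_s$. Fix $\zeta$ and a finite $W_\aL$-stable subset of $\aL_\C^*$. Approximate the $L$-admissible function $(\theta/ab_n)\varphi$ to order $j$ on this set by some $\hat x_j$, and write $T(ab_n\hat x_j)=\hat h_j$. Then the entire function $\Pi\,T(\theta\varphi)-\Pi\hat h_j$ vanishes to order $j$ on the set. As $j$ is arbitrary, Krull's intersection theorem shows that $\Pi$ divides $\Pi\,T(\theta\varphi)$ in the local rings at these points. So $T(\theta\varphi)$ is holomorphic there and agrees with $\hat h_j$ to order $j-\deg\Pi$. Since division by $\Pi$ is continuous for locally uniform convergence, $T(\theta\varphi)$ is also holomorphic in $\zeta$.

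(c) Fix $\iota$ and $\zeta$. By Lem.~\ref{l:ent}(a), $T(\theta_\iota\varphi_\iota)$ is bounded by some polynomial times $e^{R|\re\lambda|}$. On $i\aL^*$ the $c_s$ are isometries, so there the required bound holds uniformly in $\iota$ and $\zeta$. Lem.~\ref{l:ent}(b) extends it to all $\lambda$.
\end{proof}

\subsection{Solvability on the Levi subgroup}

The complex $(P_L(E_\bullet),d_L)$ computes the $\uL$-homology of $V$ and need not be exact. Its homology can be controlled by a polynomial that does not involve $\zeta$.

\begin{prop}\label{p:L}
Under the hypothesis of Thm.~\ref{t:step}, there is $\kappa\in\cB$ that agrees on $\Sigma_0$ with a monic polynomial and lifts in degree $q$ for the complex $(P_L(E_\bullet),d_L)$.
\end{prop}

\begin{proof}
The $P_L(E)$ are the modules $P(E)$ for the group $G_1$ and the flat factor $\R\oplus\zL$, for which Thm.~\ref{t:main} is assumed. If $q=0$, then $\kappa=1$ works by Lem.~\ref{l:dual}(b), applied to the cokernel of $d_L:P_L(E_1)\to P_L(E_0)$. Let $q\ge1$.

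We use the classical Bezoutian. Write
\[
\phi_i(\Lambda)-\phi_i(\Lambda')=\sum_jm_{ij}(\Lambda,\Lambda')\,(\psi_j(\Lambda)-\psi_j(\Lambda')),\qquad m_{ij}\in\cB\otimes\cB,
\]
and $\det(m_{ij})=\sum_jy'_j\otimes y_j$. For $\Lambda'=w\Lambda$, this determinant equals $\delta(\Lambda)$ if $w\in W_L$, by \eqref{e:jac}. It vanishes if $w\notin W_L$, since the matrix then has a non-trivial kernel for regular $\Lambda$. Hence
\begin{equation}\label{e:bez}
\sum_jy_j'\,(y_jp)^\natural=|W_L|\,\delta p\qquad(p\in\cB).
\end{equation}

Let $x\in{}_\mu P_L(E_q)$ satisfy $d_Lx=0$, and let $n\ge C_0(1+|\mu|)$. By Prop.~\ref{p:T}, $T(y_jab_n\hat x)$ is the transform of a cycle in ${}_\mu P(E_q)$. As \eqref{e:res} is exact, it equals $\hat d\hat h_j$ with $h_j\in{}_\mu P(E_{q+1})$. Prop.~\ref{p:b}, Prop.~\ref{p:T}(a) and \eqref{e:bez} give $\sum_jy'_jT(y_jab_n\hat x)=|W_L|\delta ab_n\hat x$. Therefore
\[
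|W_L|\,\delta ab_n\,x=d_L\sum_jy_j'\Rad h_j .
\]
The kernel of $d_L$ in $P_L(E_q)$ is finitely generated, and every $K_L$-type occurs in some $K$-type. So the kernel is generated by the images of finitely many such $x$. For large $n_0$, the element $\kappa=\delta ab_{n_0}$ thus maps it into $d_LP_L(E_{q+1})$.

Choose a homomorphism $d':P_L(E')\to P_L(E_q)$ onto this kernel. By projectivity, $\kappa d'=d_Lh$ for a homomorphism $h$. The maps $d'$ and $d_L:P_L(E_q)\to P_L(E_{q-1})$ begin a resolution. By Lem.~\ref{l:dual}(b), bounded sets of cycles $u$ can be written as $u=d'v$, with $v$ bounded and with radii as in Def.~\ref{d:lift}. Then $\kappa u=d_L(hv)$.
\end{proof}

\section{Estimates uniform in the $K$-type}\label{s:est}

Now $Q$ runs through all maximal parabolic subgroups containing $MAN$, and the objects of Section~\ref{s:levi} carry an index $Q$. Put $p_Q=\kappa_Qa_Q$. On $\Sigma_0$ this agrees with a monic polynomial. For an integer $m\ge1$, let
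\[
\omega_m(\Lambda)=e^m\ \text{ if }|\Lambda|<m,\qquad\omega_m(\Lambda)=1\ \text{ if }|\Lambda|\ge m .
\]

\begin{thm}[Uniform division]\label{t:div}
There are an ideal $J\subset Z(\g)$ of finite codimension and constants $A,C_1,n_1\geq 1$ with the following property. Let $z\in J$ and $R>0$. Let $n\ge n_1$ and $m\ge n/R$ be integers, and let $f$ be a $W$-invariant entire function with $|f|\le\omega_m^{-A}e^{R|\re\Lambda|}$. Then there are $W_L$-invariant entire functions $\theta_Q$, divisible by $p_Qb_{Q,n}$, such that
\[
zf=\sum_Q\theta_Q^\natural\ \text{ on }\Sigma_0,\qquad|\theta_Q(\Lambda)|\le C(1+|\Lambda|)^Ne^{C_1R|\re\Lambda|}.
\]
Here $C$ and $N$ depend on $z$ and $R$, but not on $n$, $m$ or $f$.
\end{thm}

We will use Skoda's theorem \cite[Thm.~1]{Sk}, with his parameter $\alpha=2$.
\begin{itemize}
\item[(Sk)] Let $(g_i)$ be a finite or infinite sequence of entire functions on $\C^\ell$ with $|g|^2=\sum|g_i|^2$ locally bounded, and let $\Phi$ be plurisubharmonic. If $F$ is entire and $\int|F|^2|g|^{-4\ell-2}e^{-\Phi}=C<\infty$, then $F=\sum g_ih_i$ with entire $h_i$ satisfying $\int|h|^2|g|^{-4\ell}e^{-\Phi}\le2C$.
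\end{itemize}

\begin{proof}[Proof of Thm.~\ref{t:div}]
\emph{Step 1: zero-free cones.} For $c_0>0$, put
\[
\Gamma_Q=\{\lambda\in\aL_\C^*:\ |\langle\lambda+t\chi_Q,\beta\rangle|\ge c_0(|\lambda|+t)\ \text{ for all }t\ge0,\ \beta\in\Delta(\uL)\}.
\]
For small $c_0$, each $\Gamma_Q$ contains $0$, and the sets $W_\aL\Gamma_Q$ cover $\aL_\C^*$. To see this, let $x$ be the longer of the real and imaginary parts of $\lambda$, and conjugate $x$ to be dominant. Some simple restricted root $\alpha$ has $\langle x,\alpha\rangle\ge c|\lambda|$. Take the $Q$ for which $\alpha$ occurs in $\uL$. Then $|\langle\lambda+t\chi_Q,\beta\rangle|\ge c|\lambda|$ for all $\beta\in\Delta(\uL)$ and $t\ge0$. Also $|\langle\lambda+t\chi_Q,\beta\rangle|\ge c't-C|\lambda|$. Together these two bounds give the claim.

By homogeneity of $\delta_Q$, there is $c_1>0$ such that every monic $p\in\cB_Q$ satisfies
\begin{equation}\label{e:low}
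|p(\Lambda)|\ge1\quad\text{if }|\Lambda-\lambda-t\chi_Q|\le c_1(|\lambda|+t),\ \ \lambda\in\Gamma_Q,\ \ t\ge0,\ \ |\lambda|+t\ge C_p .
\end{equation}
So we can fix $\varrho\ge1+\max|\Lambda_\sigma|$ such that $|p_Q(\Lambda)|\ge1$ and $|b_Q(\Lambda+j\chi_Q)|\ge1$ for all $j\ge0$, whenever $\Lambda\in\Lambda_\sigma+\Gamma_Q$ and $|\Lambda|\ge\varrho-1$. Here $\sigma$ runs through the $M$-types that define $\Sigma_0$.

Put $\Omega_Q=\{\Lambda\in\hL^*:\dist(\Lambda,\Gamma_Q)\le\varrho\}$ and $c_2=c_1/2$. By \eqref{e:low} again, there is an integer $n_1\geq 1$ such that
\begin{equation}\label{e:free}
b_Q(\Lambda+x+j\chi_Q)\ne0\qquad\text{for }\Lambda\in\Omega_Q,\ \ j\ge n_1,\ \ |x|\le c_2(|\Lambda|+j).
\end{equation}
Put $p'_Q=p_Qb_{Q,n_1}$. This polynomial does not depend on $n$.

\emph{Step 2: the ideal.} Let $y_1,\dots,y_s$ generate the ideal of $\Sigma=W\Sigma_0$, which is a finite union of affine subspaces. Let $\mathfrak j\subset\C[\hL^*]$ be the ideal generated by the $y_i$ and all $p'_Q\circ w$. Let $\Theta(\Lambda)$ be the maximum of the $|y_i(\Lambda)|$ and of those $|p'_Q(w\Lambda)|$ for which $w\Lambda\in\Omega_Q$. We claim that
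\begin{equation}\label{e:Theta}
\Theta(\Lambda)\ge c(1+|\Lambda|)^{-N}\qquad\text{for }|\Lambda|\ge\varrho .
\end{equation}
By Step 1, $\Sigma$ is the union of the sets $W(\Lambda_\sigma+\Gamma_Q)$. Suppose that $\dist(\Lambda,\Sigma)\le\epsilon(1+|\Lambda|)^{-N'}$, with $\epsilon$ small and $N'$ large. Then some $w\Lambda$ lies within this distance of a point of $\Lambda_\sigma+\Gamma_Q$ at which $|p'_Q|\ge1$. So $w\Lambda\in\Omega_Q$ and $|p'_Q(w\Lambda)|\ge1/2$. For the remaining $\Lambda$, already $\max|y_i|$ satisfies \eqref{e:Theta}, because the ideal of $\Sigma$ contains all products of affine equations, one for each of the subspaces.

By \eqref{e:Theta}, the zero set of $\mathfrak j$ is bounded, hence finite. So $J=\mathfrak j^{2\ell+1}\cap Z(\g)$ has finite codimension. For $|\Lambda|\le\varrho$, every $w\Lambda$ lies in every $\Omega_Q$, and $\Theta$ dominates all generators of $\mathfrak j$. Together with \eqref{e:Theta}, this gives for $z\in J$
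\begin{equation}\label{e:z}
|z(\Lambda)|\le C(1+|\Lambda|)^N\Theta(\Lambda)^{2\ell+1}\qquad(\Lambda\in\hL^*).
\end{equation}

\emph{Step 3: peak functions.} Let $d_0\ge1$ bound the degrees of the $b_Q$. Fix $Q$ and $\Lambda_0\in\Omega_Q$, and put $b^*=b_{Q,n}/b_{Q,n_1}$. If a polynomial $p$ of degree at most $d_0$ has no zero within distance $\rho_0$ of $\Lambda_0$, then factoring it on complex lines through $\Lambda_0$ gives
\[
|p(\Lambda_0+x)p(\Lambda_0-x)|\le|p(\Lambda_0)|^2(1+|x|^2/\rho_0^2)^{d_0}.
\]
We apply this to the factors of $b^*$, with $\rho_0=c_2(|\Lambda_0|+j)$ by \eqref{e:free}. Since $m^m/m!\le e^m$, we have $\prod_{j\ge1}\max\{1,m/(|\Lambda_0|+j)\}\le\omega_m(\Lambda_0)$. We obtain
\[
\left|\frac{b^*(\Lambda_0+x)\,b^*(\Lambda_0-x)}{b^*(\Lambda_0)^2}\right|\le\omega_m(\Lambda_0)^{2d_0}\Big(1+\frac{|x|^2}{(c_2m)^2}\Big)^{d_0n}.
\]

In real orthonormal coordinates, let $S(x)=\prod_{i=1}^\ell\big(\sinh(\sqrt3x_i)/(\sqrt3x_i)\big)^2$. Then $S(0)=1$ and $|S(x)|\le e^{2\sqrt{3\ell}\,|\re x|}$. The inequality $(\sin y/y)^2\le(1+y^2/3)^{-1}$ gives $|S(x)|\le(1+|x|^2)^{-1}$ for imaginary $x$. Put
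\[
\Psi(x)=\frac{b^*(\Lambda_0+x)\,b^*(\Lambda_0-x)}{b^*(\Lambda_0)^2}\,S\Big(\frac{x}{c_2m}\Big)^{d_0n},\qquad R_1=\frac{2\sqrt{3\ell}\,d_0}{c_2}\,R .
\]
Since $n/m\le R$, Lem.~\ref{l:ent}(b) with $N_0=0$ yields
\begin{equation}\label{e:peak}
\Psi(0)=1,\qquad|\Psi(x)|\le\omega_m(\Lambda_0)^{2d_0}e^{R_1|\re x|}.
\end{equation}

\emph{Step 4: division.} In this step, constants may depend on $z$ and $R$, but not on $n$, $m$ or $f$. Let $N_1=\ell+1+\max\deg p'_Q$. Let $\mathcal H_Q$ be the Hilbert space of entire functions $\theta$ that are divisible by $p_Qb_{Q,n}=p'_Qb^*$ and satisfy
\[
\|\theta\|^2=\int_{\hL^*}|\theta|^2e^{-2R_1|\re\Lambda|}(1+|\Lambda|^2)^{-N_1}<\infty .
\]
Let $(g_{Q,i})_i$ be an orthonormal basis. Then $\sum_i|g_{Q,i}(\Lambda)|^2=\sup_{\|\theta\|=1}|\theta(\Lambda)|^2$. Let $g$ be the sequence of all $g_{Q,i}\circ w$ and all $y_i$. The mean value inequality gives $|g|\le C(1+|\Lambda|)^Ne^{R_1|\re\Lambda|}$.

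For $\Lambda_0\in\Omega_Q$, the function $p'_Q(\Lambda)\Psi(\Lambda-\Lambda_0)$ lies in $\mathcal H_Q$ and takes the value $p'_Q(\Lambda_0)$ at $\Lambda_0$. By \eqref{e:peak}, its norm is at most $C\omega_m(\Lambda_0)^{2d_0}e^{R_1|\re\Lambda_0|}$. Therefore
\[
|g|\ge C^{-1}\Theta\,\omega_m^{-2d_0}e^{-R_1|\re\Lambda|}\qquad\text{on }\hL^* .
\]
Put $A=2d_0(2\ell+1)$ and $R_2=R+(2\ell+1)R_1$. By \eqref{e:z} and the hypothesis on $f$, we have almost everywhere
\[
|zf|\,|g|^{-2\ell-1}\le C(1+|\Lambda|)^Ne^{R_2|\re\Lambda|}.
\]

Apply (Sk) to $F=zf$ with $\Phi=2R_2|\re\Lambda|+(N+\ell+1)\log(1+|\Lambda|^2)$. Let $\theta_{Q,w}\circ w$ be the sum of the terms belonging to the $g_{Q,i}\circ w$. The series converges locally uniformly, so $p_Qb_{Q,n}$ divides $\theta_{Q,w}$. On $\Sigma$ the $y_i$ vanish, so $zf=\sum_{Q,w}\theta_{Q,w}\circ w$ there. Moreover
\[
|\theta_{Q,w}\circ w|^2\le|g|^{4\ell+2}\cdot|h|^2|g|^{-4\ell}.
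\]
The $L^2$-estimate in (Sk), the upper bound for $|g|$ and the mean value inequality now give the required bound for $\theta_{Q,w}$, with $C_1R=R+2(2\ell+1)R_1$. Note that $C_1$ does not depend on $R$.

Finally, $zf$ and $\Sigma$ are $W$-invariant, so $|W|zf=\sum_{Q,w}\theta_{Q,w}^\natural$ on $\Sigma$. We take for $\theta_Q$ the $W_L$-average of $|W|^{-1}\sum_w\theta_{Q,w}$.
\end{proof}

The constant $f=1$ is not allowed in Thm.~\ref{t:div}. We will split it by means of the following cut-off functions.

\begin{lem}\label{l:cut}
For every $R_0>0$ there are $B=B(R_0)$ and $W$-invariant entire functions $\eta_m$, $m\ge1$, such that $|\eta_m|$ and $|1-\eta_m|$ are bounded by $e^{R_0|\re\Lambda|}$, and
\[
|1-\eta_m|\le e^{-Am}\ \text{ for }|\Lambda|\le m,\qquad|\eta_m|\le e^{-Am}e^{R_0|\re\Lambda|}\ \text{ for }|\Lambda|\ge Bm .
\]
\end{lem}

\begin{proof}
Put $\epsilon=e^{-A}/8$. Let $s$ be the square of the Laplace transform of a smooth radial probability density on $i\mathfrak t\oplus\aL$. Then $0\le s\le1$ at imaginary points. If the support of the density is small, then $|s|\le e^{R_0|\re\Lambda|/2}$, and $|1-s|\le\epsilon$ for $|\Lambda|\le1$. By smoothness, there is $B$ with $|s|\le\epsilon e^{R_0|\re\Lambda|/2}$ for $|\Lambda|\ge B$. Put
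\[
\eta_m(\Lambda)=\sum_{j=m}^{2m}\binom{2m}{j}s(\Lambda/m)^j\big(1-s(\Lambda/m)\big)^{2m-j}.
\]
Then $1-\eta_m$ is the corresponding sum over $j<m$. Estimating term by term gives the two displayed bounds, as $4^m2^m\epsilon^m=e^{-Am}$. The other two follow from Lem.~\ref{l:ent}(b), since $0\le\eta_m\le1$ at imaginary points.
\end{proof}

\section{On the solvability on $G/K$}\label{s:end}

\begin{proof}[Proof of Thm.~\ref{t:step}]
Take $J,A,C_1,n_1$ from Thm.~\ref{t:div}, and let $z\in J$. Let $C_2\ge n_1$ exceed the constants $C_0$ for all $Q$. We choose finite positive numbers $r,R_0\le R$ such that, with the constants of Lem.~\ref{l:decay} for $E_q$,
\begin{equation}\label{e:par}
\big(A+c_rB(R_0)\big)\,C_2/R\le\epsilon_r .
\end{equation}
This can be done in two ways.
\begin{itemize}
\item \emph{Global case:} $r$ is given, $R_0=1$, and $R$ is large.
\item \emph{Local case:} $R=R_0$ is given, and $r$ is small.
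\end{itemize}
To each $K$-type $\mu$ we attach $n=\lceil C_2(1+|\mu|)\rceil$ and $m=\lceil n/R\rceil$. Let $\cS\subset\cZ_{q,r}$ be bounded. The elements $u_\iota=u_{\mu,i}$, indexed by $\iota=(u,\mu,i)$ with $u\in\cS$, form a moderate family with values in $\cZ_{q,r}$.

\emph{Step 1: the low frequencies.} The admissible functions $e^{Am}\eta_m\hat u_\iota$ form a family of type $2R$. For $|\lambda|\ge Bm$, this follows from Lem.~\ref{l:cut} and Prop.~\ref{p:pw}(a). For $|\lambda|\le Bm$, it follows from Lem.~\ref{l:decay}, because $Am+c_rBm-\epsilon_r|\mu|$ is bounded above by \eqref{e:par}. By Prop.~\ref{p:pw}(b), there is a family $(u'_\iota)$, moderate in $\cE_{4R}$, with
\[
\hat u'_\iota=e^{Am}\eta_m\hat u_\iota .
\]
The $u'_\iota$ take values in $\cZ_{q,4R}$. For $q\ge1$, this holds since $\hat d\hat u_\iota'=0$. For $q=0$, fix $\mu$. By Prop.~\ref{p:pw}, the multiplier $\eta_m$ defines a bounded, hence continuous, map ${}_\mu\cE_r\to{}_\mu\cE_{4R}$. It commutes with $d$, so it preserves the closure of the image of $d$.

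\emph{Step 2: solving on the Levi subgroups.} The families $\Rad_Qu_\iota$ and $\Rad_Qu'_\iota$ are moderate in $\cE_{L,4R}$, and take values in the space $\cZ_{q,4R}$ of the complex $P_L(E_\bullet)$. Apply Prop.~\ref{p:L} to their values on an orthonormal basis of $E_\mu$, divided by a fixed power of $1+|\mu|$. Then extend linearly and average over $K_L$. We obtain families $v_{Q,\iota},v'_{Q,\iota}\in{}_\mu\cE_L(E_{q+1})$, moderate in $\cE_{L,R'}$ for some $R'<\infty$, with
\begin{equation}\label{e:vQ}
\hat d\,\hat v_{Q,\iota}=\kappa_Q\hat u_\iota,\qquad\hat d\,\hat v'_{Q,\iota}=\kappa_Q\hat u'_\iota .
\end{equation}
In the local case, any prescribed $R'>0$ works for all sufficiently small $R$.

\emph{Step 3: returning to $G$.} Thm.~\ref{t:div} applies to $f=1-\eta_m$ and to $f=e^{-Am}$. Divide the resulting functions by the fixed polynomials $\kappa_Q$, using Lem.~\ref{l:ent}(a). This gives $W_L$-invariant entire functions $\theta_{Q,\mu}$ and $\theta'_{Q,\mu}$, divisible by $a_Qb_{Q,n}$ and bounded by $C(1+|\Lambda|)^Ne^{C_1R|\re\Lambda|}$ uniformly in $\mu$, such that on $\Sigma_0$
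\[
z(1-\eta_m)=\sum_Q(\kappa_Q\theta_{Q,\mu})^\natural,\qquad ze^{-Am}=\sum_Q(\kappa_Q\theta'_{Q,\mu})^\natural .
\]
Put
\[
\varphi_\iota=\sum_QT_Q\big(\theta_{Q,\mu}\hat v_{Q,\iota}+\theta'_{Q,\mu}\hat v'_{Q,\iota}\big).
\]
By Prop.~\ref{p:T}(b) and (c), this is a family of admissible functions of type $C_1R+R'$. By \eqref{e:vQ} and Prop.~\ref{p:T}(a),
\[
\hat d\varphi_\iota=\sum_QT_Q\big(\kappa_Q\theta_{Q,\mu}\hat u_\iota+\kappa_Q\theta'_{Q,\mu}\hat u'_\iota\big)=z(1-\eta_m)\hat u_\iota+ze^{-Am}\hat u'_\iota=z\hat u_\iota .
\]
So Prop.~\ref{p:pw}(b) provides a family $(v_\iota)$ with $dv_\iota=zu_\iota$, moderate in $\cE_{r'}$ for $r'=2(C_1R+R')$.

\emph{Step 4: summing over the $K$-types.} Let $\mathbf C_\kk$ be the Casimir element of $K$, and let $c_\mu\ge|\mu|^2$ be its eigenvalue on $E_\mu$. For large $p$, the series in
\[
v=(1+\mathbf C_\kk)^p\sum_{\mu,i}(1+c_\mu)^{-p}\,v_{(u,\mu,i)}(e_i)
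\]
converges absolutely in $\cE_{r'}(E_{q+1})$, and $v$ stays in a bounded set as $u$ runs through $\cS$. We have $dv=\sum_{\mu,i}zu_{\mu,i}(e_i)=zu$.

Every bounded subset of $\cZ_{q,\infty}$ is bounded in some $\cE_r$ with $r<\infty$. If $q\ge1$, it lies in $\cZ_{q,r}$, and the global case applies. If $q=0$, the same four steps apply with all closures of images taken in $\cE$ and $\cE_L$. Indeed, $\eta_m$ and $\Rad_Q$ are continuous on these spaces too, and the global case uses Prop.~\ref{p:L} only from $\infty$ to $\infty$. So $z$ lifts from $\infty$ to $\infty$.

In the local case, we choose first $R'$, then $R$, and then $r$. This makes $r'=2(C_1R+R')$ arbitrarily small. Hence $z$ lifts in degree $q$.
\end{proof}

This completes the proofs of Thm.~\ref{t:main} and Cor.~\ref{c:main}.

\begin{req}
Of the four notions of solvability in \cite[Sect.~3.4]{OP}, Cor.~\ref{c:main} establishes three for all $X$: solvability on $X$, solvability on $K$-finite sections, and local solvability. We do not prove the fourth, solvability on every ball without shrinking it. Our multipliers increase the exponential type, and therefore enlarge supports.
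\end{req}

\end{document}
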